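\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\setcounter{tocdepth}{1}

\title{Twin primes on curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

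\begin{abstract}
The conjectures of Hardy--Littlewood and Chowla make sense over any global field. Sawin and Shusterman proved the twin prime and Chowla conjectures over $\F_q(t)$, for fixed odd $q$ that is large in terms of the characteristic. We prove the twin prime, Goldbach and Chowla conjectures for every curve over such a field, with a lower bound on $q$ that is independent of the curve. The estimates are uniform in the genus, and become non-trivial once the degree exceeds a fixed multiple of it. The M\"obius function is controlled by the residue theorem for quadratic forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\F_q$ be a finite field of odd characteristic $p$ and let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$. The primes of its function field $K$ are the closed points $P$ of $X$. The von Mangoldt function $\Lambda$ takes the value $\deg P$ on the positive multiples of $P$ and vanishes on all other effective divisors. The M\"obius function $\mu$ takes the value $(-1)^j$ on a sum of $j$ distinct closed points and vanishes on non-reduced divisors. We evaluate both functions on a non-zero section of a line bundle by way of its divisor, and set them equal to zero on the zero section.

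Let $h$ be the class number of $X$ and put $\rho:=hq^{1-g}/(q-1)$. By Weil's Riemann hypothesis, the mean value of $\Lambda$ on $H^0(X,L)$ tends to $\rho^{-1}$ as $\deg L\to\infty$. The twin prime problem asks for the mean value of $\Lambda(s)\Lambda(s+a)$, where $a$ is a non-zero section. The heuristic of Hardy and Littlewood predicts that it is $\rho^{-2}$, corrected by the following product.

\begin{construction}
For a divisor $D$, write $|D|:=q^{\deg D}$. The \emph{singular series} of a non-zero section $a$ of a line bundle on $X$ is
\[
\fS(a):=\prod_{a(P)=0}\Big(1-\frac1{|P|}\Big)^{-1}
\prod_{a(P)\ne0}\Big(1-\frac2{|P|}\Big)\Big(1-\frac1{|P|}\Big)^{-2}.
\]
\end{construction}

For $X=\P^1$ and $q>685090p^2$, the prediction was confirmed by Sawin--Shusterman \cite{SS1}. Our main result treats all curves at once.

\begin{theorem}\label{thm:Twin}
There is an absolute constant $C$ such that, for every line bundle $L$ on $X$ of degree $n\ge1$ and every non-zero $a\in H^0(X,L)$,
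\[
\Big|\sum_{s\in H^0(X,L)}\Lambda(s)\Lambda(s+a)-\frac{\fS(a)}{\rho^2}\,q^{n+1-g}\Big|
\le C^n\,q^{C(g+1)}\,q^{\left(1-\frac1{20p^2}\right)n}.
\]
\end{theorem}

Call a non-zero section \emph{prime} if its divisor is a single closed point with multiplicity one. Since $a$ is arbitrary, the theorem covers Goldbach's problem as well as the twin prime problem.

\begin{corollary}\label{cor:Twin}
There is an absolute constant $c$ such that the following hold whenever $q\ge c^{p^2}$.
\begin{enumerate}
\item Let $L$ have degree $n\ge cp^2(g+1)$. The number of ways of writing a non-zero $a\in H^0(X,L)$ as an ordered sum, or as a difference, of two prime sections is
\[
(1+\epsilon)\,\frac{\fS(a)\,q^{n+1-g}}{\rho^2n^2},\qquad |\epsilon|\le q^{-n/(40p^2)}.
\]
In particular, this number is positive.
\item Let $A$ be the coordinate ring of a non-empty affine open subset of $X$. For each non-zero $a\in A$, there are infinitely many $f\in A$ such that $f$ and $f+a$ both generate prime ideals.
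\end{enumerate}
\end{corollary}

Along the way we obtain Chowla's conjecture, with the same kind of uniformity.

\begin{theorem}\label{thm:Chowla}
For each $r\ge1$ there is a constant $C$, depending only on $r$, such that for every line bundle $L$ on $X$ of degree $n\ge1$ and all distinct $a_1,\ldots,a_r\in H^0(X,L)$,
\[
\Big|\sum_{s\in H^0(X,L)}\mu(s+a_1)\cdots\mu(s+a_r)\Big|
\le C^n\,q^{C(g+1)}\,q^{\left(1-\frac1{2p}\right)n}.
\]
\end{theorem}

This is a special case of Theorem~\ref{thm:Mobius}, which allows congruence conditions and twists by Kloosterman fractions.

We now describe the proof. Its overall plan is that of \cite{SS1}. One splits the space of sections into cosets of a space of $p$th powers, identifies $\mu$ on each coset with a product of quadratic characters, and estimates the resulting short sums by \'etale cohomology. The passage from $\mu$ to $\Lambda$, with Kloosterman fractions handling the critical range, also follows that paper. The periodicity of $\mu$ along $p$th powers was discovered by Conrad--Conrad--Gross, who studied it both on the line and in higher genus \cite{CCG0,CCG}.

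On the line, the identification of $\mu$ rests on Pellet's formula and on resultants of polynomials. On a general curve, we read off $\mu(D)$ from the trace form of $\sO_D$, and use the residue theorem in the Witt group to move this form to the zeros of a differential. The geometric estimate comes from the observation that the evaluation hyperplanes in a Riemann--Roch space behave as if they were in general position, away from a locus of dimension at most $g$. Neither step chooses a map $X\to\P^1$, which is why the condition on $q$ does not involve $X$.

\begin{remark}
In the limit $q\to\infty$ with the degree fixed, the Hardy--Littlewood conjecture is due to Bary-Soroker \cite{BS} on the line and to Bank--Foster \cite{BF} on curves. For fixed $q$, the second paper of Sawin--Shusterman \cite{SS2} treats M\"obius sums along polynomials and the quadratic Bateman--Horn conjecture, again over $\F_q[t]$. We know of no earlier asymptotic formula for prime pairs on a fixed curve of positive genus. We do not treat characteristic two or small $q$, and for $g=0$ our lower bound on $q$ is much larger than that of \cite{SS1}.
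\end{remark}

\subsection*{Outline}
In \S\ref{sec:Prelim}, we fix notation and collect some standard estimates. In \S\ref{sec:Res}, we compute the M\"obius function along $p$th powers. In \S\ref{sec:Char}, we bound character sums over Riemann--Roch spaces. These two results are combined in \S\ref{sec:Mob} to bound correlations of $\mu$. Finally, in \S\ref{sec:Pairs}, we deduce Theorem~\ref{thm:Twin} and Corollary~\ref{cor:Twin}.

\section{Preliminaries}\label{sec:Prelim}

In this section, we set up the conventions used in the rest of the paper.

\begin{notation}
Each estimate below involves an integer $n\ge1$. We write $A\lesssim B$ if $|A|\le C^nq^{C(g+1)}B$ for a constant $C$. This constant, and those implied by $O(-)$, may depend on $r$ in \S\ref{sec:Mob} and are absolute elsewhere.

We abbreviate $H^0(X,L)$ to $H^0(L)$. For an effective divisor $E$, the notation $E\mid s$ means that the section $s$ vanishes on the subscheme $E$. We write $(E,E')$ and $[E,E']$ for the minimum and maximum of two divisors. After choosing a local generator of the line bundle at a closed point $P$, we regard $s(P)$ as an element of the residue field $k(P)$.

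Let $\chi_P$ be the quadratic character of $k(P)^\times$, and let
\[
\psi_P(z):=\exp\big(2\pi i\Tr_{k(P)/\F_p}(z)/p\big).
\]
Both characters are invariant under $z\mapsto z^p$. The corresponding characters for $\F_q$ are denoted $\chi$ and $\psi$. By convention, \emph{the expressions $\chi_P(z)^e$ and $\psi_P(c/z)$ vanish at $z=0$, even if $e=0$ or $c=0$.}
\end{notation}

\begin{remark}\label{rem:Standard}
The zeta function of $X$ is
\[
Z(T)=\sum_{D\ge0}T^{\deg D}=\frac{\prod_{j=1}^{2g}(1-\alpha_jT)}{(1-T)(1-qT)},\qquad|\alpha_j|=\sqrt q,
\]
and $\rho$ is the value of $(1-qT)Z(T)$ at $T=1/q$. It follows that $h$, $\rho$ and $\rho^{-1}$ are $\lesssim1$, that there are $\lesssim q^x$ effective divisors of degree $x$, and that
\[
\sum_P|P|^{-7/4}\le\log Z(q^{-7/4})=O(g+1).
\]
There are $h$ isomorphism classes of line bundles in every degree, and we have $h^0(L)\le1+\max(0,\deg L)$. An effective divisor of degree $d$ has at most $2^d$ effective subdivisors.
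\end{remark}

\begin{construction}
Let $B$ be a line bundle. The bundle $B^p:=B^{\otimes p}$ has a canonical connection, given by $\nabla(f\gamma^p)=df\otimes\gamma^p$ for $f\in K$ and $\gamma$ any non-zero rational section of $B$. The rational sections killed by $\nabla$ are exactly the $p$th powers of rational sections of $B$. If the poles of $F$ are bounded by an effective divisor $D$, then those of $\nabla F$ are bounded by $2D$. As local generators of $B^p$ we always use the $p$th powers of the chosen local generators of $B$.
\end{construction}

\section{The M\"obius function and residues of quadratic forms}\label{sec:Res}

In this section, we express the restriction of $\mu$ to a coset of $p$th powers in terms of quadratic characters.

Let $\omega$ be a non-zero rational differential on $X$. If $\ord_P\omega$ is odd, write $\omega=v\pi^{2j-1}d\pi$, with $\pi$ a uniformizer and $v$ a unit at $P$, and let $\partial_P\omega$ be the rank one quadratic form $\langle v(P)\rangle$ over $k(P)$. If $\ord_P\omega$ is even, set $\partial_P\omega:=0$. Up to isometry, $\partial_P\omega$ is independent of $\pi$, and it is unchanged when $\omega$ is multiplied by a non-zero square in the completion $K_P$.

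\begin{theorem}[Geyer--Harder--Knebusch--Scharlau \cite{GHKS}]\label{thm:Residue}
The quadratic form $\bigoplus_P\Tr_{k(P)/\F_q}(\partial_P\omega)$ is hyperbolic.
\end{theorem}

We will take determinants in this statement. Frobenius permutes the embeddings of $k(P)$ in $\overline\F_q$ cyclically, so the discriminant of $k(P)/\F_q$ is a square exactly when $\deg P$ is odd. Hence
\begin{equation}\label{eqn:Det}
\chi\big(\det\Tr_{k(P)/\F_q}\langle z\rangle\big)=(-1)^{\deg P-1}\chi_P(z),\qquad z\in k(P)^\times.
\end{equation}

\begin{proposition}\label{prop:Pellet}
Let $L$ and $B$ be line bundles and let $t\in H^0(L\otimes B^{-p})$ be non-zero. Let $F$ be a rational section of $B^p$ with $tF\in H^0(L)$ and $\nabla F\ne0$. Let $T$ be the set of closed points at which $F$ is regular and at least one of $t$, $\nabla F$ vanishes. Then there are $\varepsilon\in\{0,1,-1\}$ and $\alpha_P\in k(P)$ such that, for all $u\in H^0(B)$,
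\[
\mu\big(t(F+u^p)\big)=\varepsilon\prod_{P\in T}\chi_P\big(\alpha_P+u(P)\big)^{\ord_P\nabla F}.
\]
\end{proposition}

\begin{proof}
Put $F_u:=F+u^p$, so that $\nabla F_u=\nabla F$. For $P\in T$, define $\alpha_P$ by $\alpha_P^p=F(P)$. Then $F_u(P)=(\alpha_P+u(P))^p$.

At a pole of $F$, the order of $tF_u$ is independent of $u$. If this order is at least two at some pole, or if $t$ has a multiple zero at a point that is not a pole of $F$, we take $\varepsilon=0$. Assume that neither happens. Then $\dv(tF_u)$ is reduced if and only if $F_u$ has no zero in $T$. If $F_u$ has a zero in $T$, both sides of the formula vanish, so we consider only the remaining $u$. For these, $\dv(tF_u)$ is the disjoint sum of a fixed reduced divisor and the divisor of zeros $D_u$ of $F_u$. The divisor $D_u$ is reduced, and its degree is independent of $u$.

Fix a non-zero rational section $\gamma$ of $B$ and let $\omega_u:=F_u\nabla F/\gamma^{2p}$. If $f_u$ is the function representing $F_u$ in the local trivialization at $P$, then $\omega_u$ is $f_u\,df_u$ times a square. Its residues are as follows.
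\begin{enumerate}
\item At a point of $D_u$, the function $f_u$ is a uniformizer, so $\partial_P\omega_u=\langle1\rangle$.
\item At a pole of $F$, the ratio $f_u/f_0$ is a unit with value $1$, hence a square in $K_P$. So $\partial_P\omega_u$ is independent of $u$.
\item At a point of $T$ where $\ord_P\nabla F$ is odd, $\partial_P\omega_u=\langle c_PF_u(P)\rangle$, with $c_P\ne0$ independent of $u$.
\item At all other points the residue is zero.
\end{enumerate}
The hyperbolic form given by Theorem~\ref{thm:Residue} thus has rank independent of $u$, and therefore determinant independent of $u$. By \eqref{eqn:Det}, the sign
\[
(-1)^{\deg D_u}\mu(D_u)\prod_{P\in T}\chi_P(F_u(P))^{\ord_P\nabla F}
\]
is independent of $u$. This proves the formula.
\end{proof}

\begin{remark}
The proof compares the trace form of a fiber of a rational function with a sum of local terms at its critical points. It is close in spirit to the quadratic Riemann--Hurwitz formula of Levine \cite{Levine}.
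\end{remark}

\section{Character sums over Riemann--Roch spaces}\label{sec:Char}

In this section, we estimate sums of the kind produced by Proposition~\ref{prop:Pellet}. The device of removing one hyperplane with non-trivial monodromy and applying Artin vanishing is that of Cohen--Dimca--Orlik \cite{CDO}. For short sums of trace functions on the line, see \cite{SS1,SS2}.

Fix a prime $\ell\ne p$. We write $\sL_\chi(f)$ and $\sL_\psi(f)$ for the $\ell$-adic Kummer and Artin--Schreier sheaves attached to a function $f$. We need the following special case of \cite[Theorem 12]{Katz}.

\begin{theorem}[Katz]\label{thm:Katz}
There is an absolute constant $C_0$ with the following property. If $V\subset\A^N_{\overline\F_q}$ is defined by $N'$ equations of degree at most two, and $f$ is a polynomial of degree at most one, then $\sum_i\dim H^i_c(V,\sL_\psi(f))\le C_0^{N+N'}$.
\end{theorem}

\begin{proposition}\label{prop:CharSum}
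Let $B$ be a line bundle of degree $\beta\ge2g+1$, and put $m:=h^0(B)=\beta+1-g$. For $j$ in a finite set $J$, let $P_j$ be a closed point, let $\alpha_j,c_j\in k(P_j)$, and let $e_j$ be an integer. Put $R:=\sum_j\deg P_j$. Suppose there is an index $j_0$ such that $e_{j_0}$ is odd, $c_{j_0}=0$, and $P_j\ne P_{j_0}$ for all $j\ne j_0$. Then
\[
\Big|\sum_{u\in H^0(B)}\prod_{j\in J}\chi_{P_j}\big(\alpha_j+u(P_j)\big)^{e_j}\,
\psi_{P_j}\Big(\frac{c_j}{\alpha_j+u(P_j)}\Big)\Big|
\le C_0^{m+4R}\,q^{(m+g+1)/2}.
\]
\end{proposition}

\begin{proof}
View $H^0(B)$ as an affine space $\A^m$ over $\F_q$. The norm of $\alpha_j+u(P_j)$ from $k(P_j)$ to $\F_q$ is a polynomial $N_j$ on $\A^m$. The trace of $c_j/(\alpha_j+u(P_j))$ is a regular function $S_j$ on $\{N_j\ne0\}$. Our sum is the sum of the Frobenius traces of the rank one, weight zero sheaf
\[
\sF:=\sL_\chi\Big(\prod_jN_j^{e_j}\Big)\otimes\sL_\psi\Big(\sum_jS_j\Big)
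\quad\text{on}\quad Y:=\Big\{\prod_jN_j\ne0\Big\}.
\]
By the trace formula and Deligne's bound on weights \cite{Deligne}, it suffices to show that the geometric cohomology $H^*_c(Y,\sF)$ has dimension at most $C_0^{m+4R}$ and vanishes in degrees greater than $m+g+1$. From now on we work over $\overline\F_q$.

Compactify $\A^m$ to $\P^m$, with hyperplane at infinity $H_0=\{l_0=0\}$. The factors of the $N_j$ give linear forms $l_1,\ldots,l_R$, with zero loci $H_1,\ldots,H_R$. The restriction of $l_i$ to $\{l_0=0\}$ is evaluation at a geometric point $x_i$ of $X$. After reindexing the constants, we have
\[
\sF\simeq\bigotimes_{i=1}^R\sL_\chi(l_i/l_0)^{\otimes e_i}\otimes\sL_\psi(c_il_0/l_i),
\]
where $e_1$ is odd, $c_1=0$, and $x_i\ne x_1$ for $i\ge2$.

The $2R$ equations $y_i^2=l_i/l_0$ and $z_i\cdot(l_i/l_0)=1$ define a closed subscheme of $\A^{m+2R}$ that is a finite \'etale cover of $Y$. On this cover, $\sF$ becomes $\sL_\psi(\sum c_iz_i)$. Pullback to the cover is injective on compactly supported cohomology, so Theorem~\ref{thm:Katz} gives the bound on the dimension.

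We turn to the vanishing. Let $\Gamma\subset H_1$ be the union of the linear spaces $\bigcap_{i\in I}H_i$, taken over those $I\subset\{0,2,\ldots,R\}$ for which $l_1$ lies in the span of $(l_i)_{i\in I}$. We claim that $\dim\Gamma\le g$. By Riemann--Roch, evaluations at any $\beta-2g+1$ distinct points are linearly independent on $H^0(B)$. For $I$ as above, evaluation at $x_1$ is a linear combination of the evaluations at the $x_i$ with $i\in I\setminus\{0\}$, and none of these points is $x_1$. So at least $\beta-2g+1$ of them are distinct. The linear space in question therefore has dimension at most $m-(\beta-2g+1)=g$, as claimed.

Let $W:=\P^m\setminus H_1$, with inclusion $\iota:W\to\P^m$, and let $\sF_!$ be the extension by zero of $\sF$ to $W$. Put
\[
\mathcal K:=(R\iota_*\sF_!)|_{H_1}.
\]
We claim that $\mathcal K$ is supported on $\Gamma$. Take $y\in H_1\setminus\Gamma$. Choose a linear form $\nu$ that does not vanish at $y$, taking $\nu=l_0$ if $y\notin H_0$. By the definition of $\Gamma$, there are affine coordinates $v_1,\ldots,v_m$ on $\{\nu\ne0\}$, centered at $y$, such that $v_1=l_1/\nu$ and such that $l_i/\nu$ depends only on $v_2,\ldots,v_m$ whenever $i\ne1$ and $y\in H_i$. Our choice of $\nu$ ensures that $l_0/\nu$ also depends only on $v_2,\ldots,v_m$. If $i\ge2$ and $y\notin H_i$, the $i$th factor of $\sF$ is the product of $\sL_\chi(l_0/\nu)^{\otimes e_i}$ with a sheaf that is lisse near $y$.

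Thus, near $y$ and up to tensoring with a lisse sheaf, $\sF_!$ is an external product $\sL_\chi(v_1)\boxtimes\mathcal G$, with $\mathcal G$ a constructible sheaf on $\A^{m-1}$. The derived direct image of $\sL_\chi(v_1)$ from $\mathbb G_m$ to $\A^1$ has zero stalk at the origin. The K\"unneth formula for direct images now gives $\mathcal K_y=0$, which proves the claim.

The complex $\sF_![m]$ lies in non-positive perverse degrees, and both $W$ and $\iota$ are affine. By Artin's theorem \cite[4.1.1]{BBD}, we have $H^i(W,\sF_!)=0$ for $i>m$, and $\mathcal K[m]$ lies in non-positive perverse degrees. Since the support of $\mathcal K$ has dimension at most $g$, it follows that $H^i(H_1,\mathcal K)=0$ for $i>m+g$. The exact sequence
\[
H^{i-1}(H_1,\mathcal K)\to H^i_c(Y,\sF)\to H^i(W,\sF_!)
\]
gives the required vanishing.
\end{proof}

\section{Correlations of the M\"obius function}\label{sec:Mob}

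In this section, we prove our general estimate for $\mu$. To apply Proposition~\ref{prop:CharSum}, we need the differential in Proposition~\ref{prop:Pellet} to have a zero of odd order outside a prescribed set. The next lemma shows that this rarely fails.

\begin{lemma}\label{lem:Squares}
Let $N$ be a line bundle of degree $d\ge0$, let $\Theta\subset H^0(N)$ be an affine subspace, and let $\Sigma$ be a finite set of closed points. The number of non-zero $\theta\in\Theta$ having even order at every point outside $\Sigma$ is at most
\[
\big(2^{\#\Sigma+2g+1}\,4^d\,q\cdot\#\Theta\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The functions with even divisor, taken modulo squares, form an extension of $\Pic(X)[2]$ by $\F_q^\times/\F_q^{\times2}$. The sections being counted therefore fall into at most $2^{\#\Sigma+2g+1}$ classes modulo $K^{\times2}$. By the Cauchy--Schwarz inequality, it suffices to show that there are at most $4^dq\cdot\#\Theta$ pairs of non-zero $\theta,\theta'\in\Theta$ with $\theta'=z^2\theta$ for some $z\in K$.

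Consider such a pair, with difference $\sigma:=\theta-\theta'\ne0$. The section $z\theta$ is regular, because its square is $\theta\theta'$. Hence $\theta_\pm:=(1\pm z)^2\theta$ lie in $H^0(N)$, and they satisfy
\[
\theta_+\theta_-=\sigma^2,\qquad\theta_++\theta_-=2(\theta+\theta').
\]
Given $\sigma$, the first identity leaves at most $4^d(q-1)$ choices for $\theta_+$. Each choice determines $\theta_-$, and then $\theta$ and $\theta'$. There are fewer than $\#\Theta$ possible values of $\sigma$, and at most $\#\Theta$ pairs with $\theta=\theta'$.
\end{proof}

\begin{theorem}\label{thm:Mobius}
Let $r,n\ge1$, and let $M,L_1,\ldots,L_r$ be line bundles with $\deg M\ge0$ and $\deg L_i\le n$. Let $b_i\in H^0(L_i)$ and $0\ne t_i\in H^0(L_i\otimes M^{-1})$, and suppose that the rational sections $b_i/t_i$ of $M$ are distinct. Let $E$ be a reduced effective divisor of degree at most $n$, and let $c_P\in k(P)$ for $P\in E$. Then
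\[
\sum_{w\in H^0(M)}\ \prod_{i=1}^r\mu(b_i+t_iw)\prod_{P\in E}\psi_P\Big(\frac{c_P}{w(P)}\Big)
\lesssim q^{\left(1-\frac1{2p}\right)\deg M}.
\]
\end{theorem}

\begin{proof}
Note that $\deg M\le n$. If $q\le r$ or $\deg M<p(4g+2)$, the trivial bound $q^{\deg M+1}$ suffices. We exclude these cases, so that in particular $g,p\le n$. Choose a line bundle $B$ with
\[
2g+1\le\deg(M\otimes B^{-p})\le2g+p.
\]
Then $\deg B\ge2g+1$ and $m:=h^0(B)\ge\deg M/p-2g$.

We first choose the space of $p$th powers. For $i\ge2$, let $d_i:=b_1/t_1-b_i/t_i\ne0$. The sections $b\in H^0(M\otimes B^{-p})$ with $\nabla(b/d_i)=0$ form a linear subspace. This subspace is proper: the bundle $M\otimes B^{-p}$ is very ample, so the ratios of its sections are not all $p$th powers. As $q>r$, we may choose a non-zero $b$ outside all of these subspaces. Then $\nabla(d_i/b)\ne0$ for every $i\ge2$.

For $w\in H^0(M)$, set
\[
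F_i(w):=\frac{b_i+t_iw}{t_ib},\qquad\theta_i(w):=\nabla F_i(w).
\]
For $u\in H^0(B)$ we have $F_i(w+bu^p)=F_i(w)+u^p$. So each $\theta_i$ is constant on the cosets of the subgroup $G:=\{bu^p:u\in H^0(B)\}$, which has order $q^m$. Moreover, $\theta_1(w)-\theta_i(w)=\nabla(d_i/b)$ is independent of $w$.

Let $\Sigma$ consist of the points of $E$, the zeros of $b$ and of the $t_i$, and the zeros of the $\nabla(d_i/b)$. Then $\#\Sigma=O(n)$. Call $w$ \emph{good} if all the $\theta_i(w)$ are non-zero and $\theta_1(w)$ has odd order at some point outside $\Sigma$. This depends only on the coset $w+G$.

We next bound the number of $w$ that are not good. Each $\theta_i$ is an affine map with linear part $w\mapsto\nabla(w/b)$. The kernel of this linear map consists of the $bu^p$ with $u$ a rational section of $B$ whose poles are bounded by $\lfloor\dv(b)/p\rfloor$. It thus has dimension at most $1+\deg M/p$. Since $p\ge3$, the image of each $\theta_i$ has at least $q^{2\deg M/3-g}$ elements. The image of $\theta_1$ is an affine subspace of
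\[
H^0\big(\Omega^1_X\otimes B^p(2\dv(t_1b))\big),
\]
and this line bundle has degree $O(n)$. By Lemma~\ref{lem:Squares}, the proportion of $w$ that are not good is $\lesssim q^{-\deg M/3}$. As $1/3\ge1/(2p)$, their contribution is acceptable.

Finally, let $w$ be good, and consider the summand at $w+bu^p$ as a function of $u$. Proposition~\ref{prop:Pellet}, with $t=t_ib$ and $F=F_i(w)$, writes the $i$th M\"obius factor as a constant in $\{0,1,-1\}$ times a product of characters, indexed by a set $T_i$ of total degree $O(n)$. The factor at $P\in E$ is constant if $b(P)=0$. Otherwise it equals $\psi_P(c/(\alpha+u(P)))$, where $\alpha^p=w(P)/b(P)$ and $c^p=c_P/b(P)$.

Choose $P_0\notin\Sigma$ at which $\theta_1(w)$ has odd order. All the $F_i(w)$ are regular at $P_0$, so $\theta_1(w)$ vanishes there, and $P_0$ occurs in $T_1$ with odd exponent. For $i\ge2$, the difference $\theta_1(w)-\theta_i(w)$ does not vanish at $P_0$, so $P_0\notin T_i$. Also $P_0\notin E$. Proposition~\ref{prop:CharSum} therefore applies with $R=O(n)$, and the sum over $w+G$ is $\lesssim q^{m/2}$. There are $q^{h^0(M)-m}$ cosets, so the good ones contribute $\lesssim q^{\deg M-m/2}\lesssim q^{(1-1/(2p))\deg M}$.
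\end{proof}

Theorem~\ref{thm:Chowla} is the case $M=L_i=L$, $t_i=1$, $b_i=a_i$ and $E=0$.

\section{Prime pairs}\label{sec:Pairs}

In this section, we prove Theorem~\ref{thm:Twin} and its corollary. Fix $L$ of degree $n$ and $0\ne a\in H^0(L)$, and set
\[
\delta:=\frac1{10p},\qquad\eta:=\frac\delta{2p}=\frac1{20p^2}.
\]
Both the sum and the main term in Theorem~\ref{thm:Twin} are $\lesssim q^n$. If $n<20p(g+1)$, then $q^{\eta n}\lesssim1$ and there is nothing to prove. So we assume that $n\ge20p(g+1)$, that is, $\delta n\ge2g+2$.

The identity $\Lambda(D)=-\sum_{0\le E\le D}\mu(E)\deg E$ gives
\begin{equation}\label{eqn:Expand}
\sum_s\Lambda(s)\Lambda(s+a)=\sum_{0\le x,y\le n}xy\,S(x,y),
\end{equation}
where
\[
S(x,y):=\sum_{\substack{\deg E_1=x\\ \deg E_2=y}}\mu(E_1)\mu(E_2)\,
\#\{s\ne0,-a:\ E_1\mid s,\ E_2\mid s+a\}.
\]
Here and below, sums are over effective divisors. The solutions $s\in H^0(L)$ of $E_1\mid s$ and $E_2\mid s+a$, if there are any, form a coset of $H^0(L(-[E_1,E_2]))$.

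We put $x^*:=\min(x,n-x)$ and $y^*:=\min(y,n-y)$, and treat three ranges in turn.

\subsection{The main term}

\begin{lemma}\label{lem:Main}
We have
\[
\sum_{x+y\le(1-\delta)n}xy\,S(x,y)-\frac{\fS(a)}{\rho^2}\,q^{n+1-g}\lesssim q^{(1-\delta)n}.
\]
\end{lemma}

\begin{proof}
In this range, $L(-[E_1,E_2])$ has degree greater than $2g-2$. By Riemann--Roch, the two congruences are soluble if and only if $(E_1,E_2)\mid a$, and they then have $q^{n+1-g}/|[E_1,E_2]|$ solutions. Excluding $s=0,-a$ changes this number by at most two. Hence
\[
S(x,y)-q^{n+1-g}\gamma(x,y)\lesssim q^{x+y},\qquad
\gamma(x,y):=\sum_{\substack{\deg E_1=x,\ \deg E_2=y\\(E_1,E_2)\mid a}}\frac{\mu(E_1)\mu(E_2)}{|[E_1,E_2]|}.
\]

Write $A_P:=T^{\deg P}/|P|$ and $B_P:=U^{\deg P}/|P|$. The generating function of the $\gamma(x,y)$ is
\[
\Phi(T,U):=\sum_{x,y\ge0}\gamma(x,y)T^xU^y=\frac{\Psi(T,U)}{Z(T/q)Z(U/q)},
\]
where
\[
\Psi:=\prod_{a(P)=0}\frac{1-A_P-B_P+|P|A_PB_P}{(1-A_P)(1-B_P)}
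\prod_{a(P)\ne0}\Big(1-\frac{A_PB_P}{(1-A_P)(1-B_P)}\Big).
\]
Suppose $|T|,|U|\le q^{1/8}$. Then $|A_P|,|B_P|\le|P|^{-7/8}<1/2$. The first product has at most $n$ factors, each $O(1)$, and the factors of the second are $1+O(|P|^{-7/4})$. By Remark~\ref{rem:Standard}, $\Phi$ is holomorphic near this polydisc and $\lesssim1$ on it. Cauchy's estimate gives $\gamma(x,y)\lesssim q^{-(x+y)/8}$.

We may therefore extend the sum of the $xy\,\gamma(x,y)$ to all $x,y\ge0$, with an error $\lesssim q^{-(1-\delta)n/8}\le q^{-\delta n}$. The function $1/Z(T/q)$ vanishes at $T=1$ and has derivative $-1/\rho$ there. So
\[
\sum_{x,y\ge0}xy\,\gamma(x,y)=\frac{\partial^2\Phi}{\partial T\,\partial U}(1,1)
=\frac{\Psi(1,1)}{\rho^2}=\frac{\fS(a)}{\rho^2}.\qedhere
\]
\end{proof}

\subsection{Large divisors}

\begin{lemma}\label{lem:Large}
If $x+y>(1-\delta)n\ge x^*+y^*$, then $S(x,y)\lesssim q^{(1-\eta)n}$.
\end{lemma}

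\begin{proof}
Put $a_1:=0$ and $a_2:=a$. Let $I\subset\{1,2\}$ be the set of indices with $\deg E_i>n/2$; the hypothesis implies that $I$ is non-empty. We change variables by setting $D_i:=\dv(s+a_i)-E_i$ for $i\in I$ and $D_i:=E_i$ otherwise. Let $d_i$ be the canonical section of $\sO(D_i)$. Then
\[
|S(x,y)|\le\sum_{\substack{\deg D_1=x^*\\ \deg D_2=y^*}}
\Big(2+\Big|\sum_{\substack{s\in H^0(L)\\D_1\mid s,\ D_2\mid s+a}}\ \prod_{i\in I}\mu\Big(\frac{s+a_i}{d_i}\Big)\Big|\Big).
\]
The term $2$ accounts for $s=0,-a$, and it contributes $\lesssim q^{(1-\delta)n}$.

Let $D:=[D_1,D_2]$, with canonical section $d$, and let $M:=L(-D)$. Then $\deg M\ge\delta n$. If the inner sum is non-empty, it runs over $s=s_0+d\cdot w$ with $w\in H^0(M)$. It is then of the type considered in Theorem~\ref{thm:Mobius}, with
\[
L_i=L(-D_i),\qquad b_i=(s_0+a_i)/d_i,\qquad t_i=d/d_i,\qquad E=0.
\]
The sections $b_i/t_i=(s_0+a_i)/d$ are distinct because $a\ne0$. The inner sum is therefore $\lesssim q^{(1-\eta)n}/|D|$. Writing $D_1$ and $D_2$ as $(D_1,D_2)$ plus a remainder, we find
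\[
\sum_{D_1,D_2}\frac1{|[D_1,D_2]|}\le\Big(\sum_{\deg D'\le n}\frac1{|D'|}\Big)^3\lesssim1.\qedhere
\]
\end{proof}

\subsection{The critical range}

\begin{lemma}\label{lem:Critical}
If $x^*+y^*>(1-\delta)n$, then $S(x,y)\lesssim q^{(1-\eta)n}$.
\end{lemma}

\begin{proof}
The hypothesis implies that $x$ and $y$ are within $\delta n$ of $n/2$. Only reduced $E_2$ contribute. Write $E_2=E_0+E$, where $a$ vanishes at every point of $E_0$ and at no point of $E$. The condition $E_2\mid s+a$ forces $E_0\mid s$.

Consider first the terms with $\deg E_0>\delta n$. There are at most $2^n$ choices of $E_0$, then at most $q^{(1-\delta)n+1}$ choices of $s$, and then at most $4^n$ choices of the pair $E_1,E_2$. These terms contribute $\lesssim q^{(1-\delta)n}$.

Now fix $E_2$ with $\deg E_0\le\delta n$. Then $E\ne0$, so $s=0$ does not satisfy $E_2\mid s+a$. We allow $s=-a$ as well, which changes $S(x,y)$ by $\lesssim q^y\le q^{(1-\delta)n}$ in total. Factoring $s=vz$ with $\dv(v)=E_1$, we see that the coefficient of $\mu(E_2)$ is
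\[
\frac1{q-1}\sum_{L_1\in\Pic^x(X)}\ \sum_{v\in H^0(L_1)}\mu(v)\,
\#\{z\in H^0(L\otimes L_1^{-1}):\ E_0\mid vz,\ E\mid vz+a\}.
\]
At each $P\in E_0$, use the identity
\[
1_{P\mid vz}=1_{P\mid v}+1_{P\mid z}-1_{P\mid v}1_{P\mid z}.
\]
This replaces the condition $E_0\mid vz$ by at most $3^n$ signed conditions of the form $E'\mid v$ and $E''\mid z$, with $E',E''\le E_0$. Fix $L_1$, $E'$ and $E''$; the number of choices is $\lesssim1$. Let $e'$ and $e''$ be the canonical sections of $\sO(E')$ and $\sO(E'')$, and put
\[
M:=L_1(-E'),\qquad N:=L\otimes L_1^{-1}(-E'').
\]
Note that $0\le\deg M\le x$. We must estimate
\begin{equation}\label{eqn:Inner}
\sum_{w\in H^0(M)}\mu(e'w)\,\#\{z\in H^0(N):\ E\mid e'e''wz+a\}.
\end{equation}

None of $a,e',e''$ vanishes at a point of $E$. So the congruence says that $w$ has no zero on $E$ and that $z|_E=\xi$, where $\xi:=-a/(e'e''w)$. By orthogonality of characters, the number of such $z$ is $q^{h^0(N(-E))}$ times the average of $\lambda(\xi)$, taken over the additive characters $\lambda$ of $H^0(E,N|_E)$ that are trivial on the image of $H^0(N)$. For each $\lambda$ there are constants $c_P\in k(P)$ such that
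\[
\lambda(\xi)=\prod_{P\in E}\psi_P\big(c_P/w(P)\big).
\]
By our convention, the right side vanishes when $w$ has a zero on $E$. Theorem~\ref{thm:Mobius}, with $r=1$, $b_1=0$ and $t_1=e'$, now shows that \eqref{eqn:Inner} is $\lesssim q^{h^0(N(-E))+x-x/(2p)}$.

We have $\deg N(-E)\le(1+\delta)n-x-y$, and there are $\lesssim q^y$ choices of $E_2$. The terms under consideration therefore contribute $\lesssim q^\kappa$, where
\[
\kappa:=\max\big(x+y,(1+\delta)n\big)-\frac x{2p}.
\]
Since $x+y\le(1+2\delta)n$ and $x\ge(\frac12-\delta)n\ge\frac7{15}n$, we obtain
\[
\kappa\le n+\frac n{5p}-\frac{7n}{30p}=n-\frac n{30p}\le(1-\eta)n.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:Twin}]
Every pair $(x,y)$ in \eqref{eqn:Expand} lies in the range of exactly one of Lemmas~\ref{lem:Main}, \ref{lem:Large} and~\ref{lem:Critical}. Since $\eta\le\delta$ and $\sum_{x,y\le n}xy\lesssim1$, the three lemmas give the theorem. Theorem~\ref{thm:Mobius} was used only with $r\le2$, so the constant is absolute.
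\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Twin}]
Each factor of $\fS(a)$ is at least $1-(|P|-1)^{-2}$, so Remark~\ref{rem:Standard} gives $\rho^2/\fS(a)\lesssim1$. The number of $s$ for which $\dv(s)$ or $\dv(s+a)$ has the form $jP$ with $j\ge2$ is $\lesssim q^{n/2}$. Every other non-zero term of the sum in Theorem~\ref{thm:Twin} comes from a pair of prime sections and equals $n^2$. Hence the number of $s$ with $s$ and $s+a$ both prime is as stated in (1), with a relative error satisfying
\[
|\epsilon|\le C_1^n\,q^{C_1(g+1)}\,q^{-n/(20p^2)}
\]
for an absolute constant $C_1\ge2$. Take $c:=C_1^{80}$, so that also $c\ge80C_1$. Under the hypotheses of (1), each of the first two factors is at most $q^{n/(80p^2)}$. This proves (1) for differences. The statement for sums follows on replacing $s$ by $-s$.

For (2), let $S$ be the finite set of points outside the given affine open subset. Take $L=\sO(j\sum_{P\in S}P)$ with $j$ large, so that $a\in H^0(L)\subset A$ and $\deg L$ exceeds the degree of every point of $S$. A prime section of $L$ then generates a prime ideal of $A$ of degree $\deg L$. We conclude by applying (1) and letting $j$ tend to infinity.
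\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} E.~Bank and T.~Foster, \emph{Correlations between primes in short intervals on curves over finite fields}, preprint, 2017.

\bibitem{BS} L.~Bary-Soroker, \emph{Hardy--Littlewood tuple conjecture over large finite fields}, Int. Math. Res. Not. (2014), 568--575.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{CDO} D.~Cohen, A.~Dimca and P.~Orlik, \emph{Nonresonance conditions for arrangements}, Ann. Inst. Fourier \textbf{53} (2003), 1883--1896.

\bibitem{CCG0} B.~Conrad, K.~Conrad and R.~Gross, \emph{Prime specialization in genus 0}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2867--2908.

\bibitem{CCG} B.~Conrad, K.~Conrad and R.~Gross, \emph{Prime specialization in higher genus II}, preprint.

\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

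\bibitem{GHKS} W.-D.~Geyer, G.~Harder, M.~Knebusch and W.~Scharlau, \emph{Ein Residuensatz f\"ur symmetrische Bilinearformen}, Invent. Math. \textbf{11} (1970), 319--328.

\bibitem{Katz} N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{Levine} M.~Levine, \emph{Aspects of enumerative geometry with quadratic forms}, Doc. Math. \textbf{25} (2020), 2179--2239.

\bibitem{SS1} W.~Sawin and M.~Shusterman, \emph{On the Chowla and twin primes conjectures over $\F_q[T]$}, Ann. of Math. \textbf{196} (2022), 457--506.

\bibitem{SS2} W.~Sawin and M.~Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, Invent. Math. \textbf{229} (2022), 751--927.

\end{thebibliography}

\end{document}
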